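\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\Log}{\mathscr{L}\mathrm{og}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\pol}{pol}
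\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\cores}{cor}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\DA}{DA}

\begin{document}

\title[Triple products of Eisenstein classes]{Triple products of Eisenstein
classes and the Bass--Tate conjecture for modular units}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the cup product of any three motivic Eisenstein classes, of
arbitrary weights and level, is zero, as Beilinson's conjectures predict. In
particular, the Milnor symbol of three modular units on a geometrically
connected modular curve over $\Q$ is torsion, which is the Bass--Tate
conjecture for these symbols. We first establish the Manin relation for
products of two Eisenstein classes in all weights. It turns the triple
products into modular symbols for $\GL_3$. The norm compatibility of the
polylogarithm imposes Hecke relations on these symbols, and we show that the
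relations force the products to vanish.
\end{abstract}
\maketitle

\section*{Introduction}

This paper has two aims. We show that products of two motivic Eisenstein
classes satisfy the Manin relation in every weight, and we deduce from this
that all products of three Eisenstein classes vanish.

Bass and Tate \cite[Ch.~I, \S5]{BT} suggested that the Milnor group
$K_n^M(F)$ of a field $F$ is torsion as soon as $n$ exceeds the Kronecker
dimension of $F$, which in characteristic zero is the transcendence degree plus
one. For number fields this follows from Garland's theorem \cite{Gar}. For
the function field of a curve over a number field it says that $K_3^M(F)$ is
torsion, and we know of no published proof for a curve of positive genus.
Beilinson's conjectures predict more generally that an affine curve over a
number field has no motivic cohomology in degree three with coefficients in a
motivic local system. It is hard to verify this even for a given class,
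because no regulator is known to be injective on these groups.

Modular curves carry a distinguished supply of classes in degree one, the
Siegel units and the Eisenstein classes of higher weight. Products of two of
them are the Beilinson--Kato elements, whose regulators are $L$-values of
modular forms \cite{Bei,Kato}. Goncharov \cite{Gon} and Brunault
\cite{Bru08,Bru20} found that symbols of two Siegel units satisfy the Manin
relation. Sharifi and Venkatesh \cite{SV} explained this by means of residues
on the square of the universal elliptic curve. Longer products have been
studied as well. Fukaya, Kato and Sharifi \cite[\S4.2]{FKS} proposed to relate
symbols of three Siegel units to the homology of $\GL_3$. Busuioc, Park,
Patashnick and Stevens \cite{BPPS} built modular symbols for $\GL_n$ out of
symbols of $n$ Siegel units. Xu \cite{Xu} gave another proof of the underlying
relations and expressed the expectation that Eisenstein symbols satisfy
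similar ones. These works give relations among the longer products, but leave
open whether the products are torsion. We prove that they are, in all weights.

The input from geometry is that the elliptic polylogarithm of Beilinson and
Levin \cite{BL} is determined by its residue. We use it in the motivic form
of Huber and Kings \cite{HK}, together with the comparison of its two
variants given by Kings \cite{Ki}. The characterization by residues yields
both the Manin relation and the norm compatibility. The first makes the triple
products into modular symbols for $\GL_3$. The second, combined with the fact
that two vectors never span $\mathbb F_p^3$, shows that these symbols are
killed by an explicit Hecke operator at every prime $p$. For symbols of two
cyclotomic units the corresponding statement is the Eisenstein property
studied in \cite{SV}.

The remaining argument concerns only arithmetic groups. On interior cohomology
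we use an archimedean estimate, as in the theorem of Manin and Drinfeld. At
the boundary we use a $p$-adic estimate at the primes dividing the level, of
the kind familiar from Hida theory.

Section \ref{sec:main} contains the precise statements.

\tableofcontents

\section*{Notations}

All schemes are smooth over $\Q$. We write $\DA(S)$ for the triangulated
category of \'etale motives over $S$ with rational coefficients, and put
$H^i(S,F):=\Hom(\Q,F[i])$. Pull-backs of coefficients along structure maps are
suppressed. For a projective system $F=(F_n)$ we let
$H^i(S,F):=\varprojlim H^i(S,F_n)$.

For an elliptic curve $\pi:\cE\to S$ let $\sH:=M_1(\cE)[-1]$ be the motive
whose realizations are the Tate modules. It is dualizable of dimension $2$. By
\cite[Theorem 3.3]{AHP} one has $\bigwedge^3\sH=0$ and a natural isomorphism of
Hopf objects
\begin{equation}\tag{$*$}\label{eq:hopf}
M(\cE)\cong\bigoplus_{i=0}^2\Sym^iM_1(\cE)=\bigoplus_{i=0}^2
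{\textstyle\bigwedge^i}\sH[i].
\end{equation}

For $N\ge3$ let $Y(N)$ be the modular curve of full level $N$ over $\Q$. We
identify the $N$-torsion sections of its universal elliptic curve with the
elements of $N^{-1}\Z^2/\Z^2$. For such an $a\neq0$, the Siegel unit is denoted
by $g_a\in\cO(Y(N))^\times\otimes\Q=H^1(Y(N),\Q(1))$. We put
$H^i(Y,-):=\varinjlim_NH^i(Y(N),-)$. The transition maps are injective, as one
sees by taking traces.

Let $W$ be a finite dimensional $\Q$-vector space. We set
\[
R^n(W):=\prod_{d\ge0}H^n(Y,\Sym^d(W\otimes\sH)(n)).
\]
The cup product makes $\bigoplus_nR^n(W)$ a graded commutative algebra,
functorial in $W$. The factor of degree $d$ of $R^n(W)$ embeds
$\GL(W)$-equivariantly into $W^{\otimes d}\otimes H^n(Y,\sH^{\otimes d}(n))$.
For $\xi\in R^1(\Q)$ and $w\in W$ we write $\xi[w]\in R^1(W)$ for the image of
$\xi$ under the map $\Q\to W$, $1\mapsto w$.

A \emph{cell} in $W^2=W\oplus W$ is a subset $C=x+\Lambda^2$, where $x\in W^2$
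and $\Lambda=\Lambda(C)$ is a lattice in $W$. The characteristic functions
$1_C$ span the $\Q$-vector space $\cS(W)$ of \emph{test functions}. The group
$\GL(W)$ acts on it by $g1_C=1_{gC}$, and one has
$\cS(W_1\oplus W_2)=\cS(W_1)\otimes\cS(W_2)$.

\section{Statement of the main results}\label{sec:main}

We state the vanishing theorem first, and then the two results from which it
is deduced.

\subsection{The vanishing of triple products}

For a non-zero $N$-torsion section $a$ and $k\ge0$, the specialization of the
polylogarithm along $a$ gives the motivic Eisenstein class
\[
\Eis^k(a)\in H^1(Y(N),\Sym^k\sH(1))
\]
(Definition \ref{def:eis}). One has $\Eis^0(a)=g_a$.

\begin{theorem}[see Section \ref{sec:proof}]\label{thm:main}
For all non-zero $N$-torsion sections $a_1,a_2,a_3$ and all
$k_1,k_2,k_3\ge0$ one has
\[
\Eis^{k_1}(a_1)\cup\Eis^{k_2}(a_2)\cup\Eis^{k_3}(a_3)=0
\]
in $H^3(Y(N),\Sym^{k_1}\sH\otimes\Sym^{k_2}\sH\otimes\Sym^{k_3}\sH(3))$.
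\end{theorem}

With $k=k_1+k_2+k_3$, this group is a direct summand of
$H^{k+3}(\cE^k,\Q(k+3))$. The function field of the Kuga--Sato variety $\cE^k$
has Kronecker dimension $k+2$, so the theorem concerns the first degree in
which the Bass--Tate conjecture applies. Three factors are needed, since
products of two Eisenstein classes are in general non-zero \cite{Bei}.

\begin{corollary}[see Section \ref{sec:units}]\label{cor:units}
\leavevmode
\begin{enumerate}
\item Every symbol of $n\ge3$ Siegel units of level $N$ is zero in
$K_n^M(\Q(Y(N)))\otimes\Q$.
\item Let $Y'$ be the quotient of $Y(N)$ by a subgroup of $\GL_2(\Z/N\Z)$ with
surjective determinant, for example $Y_0(N)$ or $Y_1(N)$. Then for all
$u_1,u_2,u_3\in\cO(Y')^\times$ the symbol $\{u_1,u_2,u_3\}$ is torsion in
$K_3^M(\Q(Y'))$.
\end{enumerate}
\end{corollary}

In particular, the modular symbols for $\GL_n$ of \cite{BPPS} vanish modulo
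torsion for all $n\ge3$.

\begin{remark}
We do not prove that the whole group $K_3^M(\Q(Y'))$ is torsion. Nor do we
treat symbols $\{c,g_a,g_b\}$ in which $c$ is an arbitrary irrational
constant. This is the reason for the condition on the determinant.
\end{remark}

\subsection{The Manin relation in all weights}

Write $\Eis(a):=(\Eis^k(a))_{k\ge0}\in R^1(\Q)$.

\begin{theorem}[see Section \ref{sec:manin}]\label{thm:manin}
Let $W$ be two-dimensional and spanned by vectors $e_0,e_1,e_2$ with sum zero.
Let $a_0,a_1,a_2$ be non-zero torsion sections with sum zero. Then
\[
\sum_{i\in\Z/3\Z}\Eis(a_{i+1})[-e_{i+2}]\cup\Eis(a_{i+2})[e_{i+1}]=0
\quad\text{in }R^2(W).
\]
\end{theorem}

The component of degree zero is the relation
$\{g_{a_0},g_{a_1}\}+\{g_{a_1},g_{a_2}\}+\{g_{a_2},g_{a_0}\}=0$ of
\cite{Gon,Bru08}.

\subsection{A vanishing theorem for modular symbols}

Let $W=\Q^3$ and let $\cB$ be its Tits building. This is the graph whose
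vertices are the lines $D$ and the planes $K$ in $W$, with an edge from $D$ to
$K$ if $D\subset K$. For a cell $C$ with $0\notin C$, let $\cB_C$ be the full
subgraph on those subspaces $W'$ for which $C\cap(W')^2=\emptyset$. If
$C'\subset C$, then $\cB_C\subset\cB_{C'}$.

\begin{theorem}[see Section \ref{sec:criterion}]\label{thm:criterion}
Let $V\subset W^{\otimes d}$ be an irreducible representation of $\GL(W)$.
Suppose that for each cell $C$ with $0\notin C$ we are given a class
$\omega_C\in H^1(\cB,V)$, such that:
\begin{enumerate}
\item[(a)] $\omega_{gC}=g\,\omega_C$ for all $g\in\GL(W)$;
\item[(b)] if $C_1,\dots,C_r$ are cells contained in $C$ and
$\sum n_j1_{C_j}=0$, then $\sum n_j\omega_{C_j}$ restricts to zero on $\cB_C$.
\end{enumerate}
Then each $\omega_C$ restricts to zero on $\cB_C$.
\end{theorem}

In Section \ref{sec:dist} we use Theorem \ref{thm:manin} to construct such
classes, whose values on hexagons in $\cB_C$ are the triple products.

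\section{The motivic polylogarithm and the Manin relation}

This section recalls the motivic elliptic polylogarithm and proves Theorem
\ref{thm:manin} by a computation of residues.

\subsection{A review of the logarithm motive}

Let $\cE/S$ be an elliptic curve, $\Lambda$ a lattice in $W$, and
$A:=\Lambda\otimes\cE$. Put $\sH_A:=W\otimes\sH$. As in \cite[\S4]{HK}, let
$L_A\in\DA(A)$ be given by the complex of \'etale sheaves
$[\Q\to A\otimes\Q]$, in degrees $0$ and $1$, which sends $1$ to the
tautological section. The \emph{logarithm} $\Log_A$ is the projective system
of the $\Log_A^{(n)}:=\Sym^nL_A$. Its transition maps come from the derivation
of the symmetric algebra that extends $L_A\to\Q$. For $A=\cE$ we write $\Log$.

The following properties are read off from this description.
\begin{enumerate}
\item[(L1)] $\Log_A^{(n)}$ is filtered with graded pieces $\Sym^k\sH_A$,
$0\le k\le n$. We identify these by means of the divided powers
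$1^{n-k}/(n-k)!$. Multiplication in the symmetric algebra makes $\Log_A$ a
module over $\Sym\sH_A$.
\item[(L2)] A homomorphism $f:A\to A'$ induces functorially a map of modules
$f_\#:\Log_A\to f^*\Log_{A'}$. It is an isomorphism if $f$ is an isogeny.
\item[(L3)] Along a torsion section $x$ the differential of $L_A$ vanishes, so
$x^*\Log_A=\prod_k\Sym^k\sH_A$. In these terms the module structure is
multiplication, and $f_\#$ is induced by $\sH_A\to\sH_{A'}$.
\item[(L4)] If $(\ell,\ell'):A\to\cE^2$ is an isomorphism, the coproduct of the
symmetric algebra followed by $\ell_\#\otimes\ell'_\#$ is an isomorphism of
pro-objects $\Log_A\cong\ell^*\Log\otimes\ell'^*\Log$. Indeed, on graded
pieces it is $\Sym(\sH\oplus\sH)\cong\Sym\sH\otimes\Sym\sH$. It is compatible
with (L1)--(L3). In particular, if $f:\cE\to A$ satisfies $\ell f=0$, then
$f_\#=1\otimes(\ell'f)_\#$.
\end{enumerate}

By (L1) these motives are unipotent, so that purity holds for them
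\cite[\S2.8]{HK} and we have the usual localization sequences. The next
proposition goes back to \cite{BL} for sheaves. We give the motivic proof,
which uses the eigenspace decomposition of \cite{HK}.

\begin{proposition}\label{prop:rigid}
Let $F\in\DA(S)$ and $c\ge1$. The restriction maps
\[
H^i(\cE,F\otimes\Log^{(n)}(1))\to
H^i(\cE\setminus\cE[c],F\otimes\Log^{(n)}(1))
\]
define the zero morphism of pro-vector spaces, and the sequence
\[
0\to H^i(\cE\setminus\cE[c],F\otimes\Log(1))\xrightarrow{\res}
H^{i-1}(\cE[c],F\otimes\Log)\to H^{i-1}(S,F)
\]
is exact. The last map is the trace of the component of degree zero.
\end{proposition}

\begin{proof}
Put $X^{(n)}:=\pi_*\Log^{(n)}(1)[2]$. There are triangles
\[
M(\cE)\otimes\Sym^n\sH\to X^{(n)}\to X^{(n-1)}\to M(\cE)\otimes\Sym^n\sH[1].
\]
The map $[2]_\#$ followed by the trace along $[2]$ acts on them. On the summand
$\bigwedge^i\sH\otimes\Sym^n\sH[i]$ of the first term it is multiplication by
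$2^{i+n}$. Hence the triangles decompose into generalized eigenspaces
\cite[Appendix A]{HK}. We write $X^{(n)}=\bigoplus_{w=0}^{n+2}X^{(n)}_w$, where
$X^{(n)}_w$ belongs to the eigenvalue $2^w$. Clearly $X^{(n)}_0=\Q$.

The extension of two successive graded pieces of $\Log$ is given by
multiplication with the class $\Q\to\sH[1]$ of $L_\cE$. On $M(\cE)$ this class
induces the diagonal followed by the projection to $M(\cE)\otimes M_1(\cE)$,
see \cite[\S4.2]{HK}. By \eqref{eq:hopf}, the connecting maps between the
graded pieces of $X_w^{(n)}$, for $1\le w\le n$, are therefore up to shifts
and non-zero scalars the differentials of the Koszul complex
\[
0\to{\textstyle\bigwedge^2}\sH\otimes\Sym^{w-2}\sH\to
\sH\otimes\Sym^{w-1}\sH\to\Sym^w\sH\to0 .
\]
This complex is split exact. Thus $X_w^{(w-1)}[-1]$ is the cokernel of the
first differential, and it maps isomorphically to $\Sym^w\sH$. It follows that
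$X_w^{(n)}=0$ for $1\le w\le n$. The summands with $w=n+1,n+2$ map to zero in
$X^{(n-2)}$, so $(X^{(n)})\cong\Q$ as pro-objects.

By the projection formula, the pro-vector space
$(H^i(\cE,F\otimes\Log^{(n)}(1)))_n$ is isomorphic to $H^{i-2}(S,F)$. The Gysin
map from $\cE[c]$ becomes the trace of the component of degree zero, which is
surjective. Both claims now follow from the localization sequence and the left
exactness of $\varprojlim$.
\end{proof}

A morphism with source $\sH^{\otimes r}$ will be written as an expression that
is linear in formal arguments $h_1,\dots,h_r$, one for each factor. For
$w\in W$ we denote by $hw$ the action of $w\otimes h$ from (L1).

\begin{lemma}\label{lem:cancel}
Let $\xi:F\to\Sym^k\sH_A$ be a morphism in $\DA(S)$ and $0\ne w\in W$. If
$(hw)\cdot\xi:\sH\otimes F\to\Sym^{k+1}\sH_A$ is zero, then $\xi=0$.
\end{lemma}

\begin{proof}
Complete $w$ to a basis of $W$. Compose the multiplication map
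$\Sym^k\sH_A\to\sH^\vee\otimes\Sym^{k+1}\sH_A$ with the action of $\sH^\vee$ by
derivations in the variables $w\otimes\sH$. By Euler's formula, the composite
is multiplication by $j+2$ on the summand of degree $j$ in $w\otimes\sH$. So
multiplication is a split monomorphism.
\end{proof}

\subsection{The polylogarithm and the Eisenstein classes}

From now on $S=Y(N)$, for varying $N$. Proposition \ref{prop:rigid}, with
$F=\sH^\vee$ and $F=\Q$, allows the following definition.

\begin{definition}
The \emph{polylogarithm} $\pol(h)\in\Hom_{\cE\setminus0}(\sH,\Log(1)[1])$ is the
unique class with residue $h\in\Sym^1\sH$. For $c>1$, the class
$\pol_c\in H^1(\cE\setminus\cE[c],\Log(1))$ is the unique class whose residue is
the divisor $c^2(0)-\cE[c]$, placed in degree zero.
\end{definition}

Comparing residues, one finds for all integers $m\neq0$ that
\begin{align}
[m]_*[m]_\#\pol(h)&=m\pol(h),\label{eq:norm}\\
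h\cdot\pol_c&=c^2\pol(h)-c\,[c]_\#^{-1}[c]^*\pol(h).\label{eq:compare}
\end{align}
The second formula and the proof of the next lemma are motivic versions of
\cite[\S\S4.3--4.4]{Ki}.

\begin{lemma}\label{lem:eis}
For a non-zero $N$-torsion section $a$ there is a unique class
$\Eis(a)\in\prod_kH^1(Y(N),\Sym^k\sH(1))$ with $a^*\pol(h)=h\cdot\Eis(a)$. Its
component of degree zero is $g_a$.
\end{lemma}

\begin{proof}
Uniqueness follows from Lemma \ref{lem:cancel}. Choose $c>1$ with
$c\equiv1\bmod 6N$ and pull back \eqref{eq:compare} along $a=ca$. Denoting
components by upper indices, we get $(c^2-c)\,a^*\pol(h)^0=0$ and
\[
(c^2-c^{-k})\,a^*\pol(h)^{k+1}=h\cdot a^*\pol_c^k\qquad(k\ge0).
\]
So the classes $(c^2-c^{-k})^{-1}a^*\pol_c^k$ have the required property.

The image of $\pol_c$ in $H^1(\cE\setminus\cE[c],\Q(1))$ is a unit with divisor
$c^2(0)-\cE[c]$. Again by comparing residues, $\pol_c$ is fixed by
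$[m]_*[m]_\#$ for $m$ prime to $c$. The unit is therefore Kato's function
${}_c\theta_\cE$, and $a^*{}_c\theta_\cE=g_a^{c^2-1}$, see \cite[\S1]{Kato}.
\end{proof}

\begin{definition}\label{def:eis}
The component $\Eis^k(a)$ of $\Eis(a)$ in degree $k$ is the \emph{$k$-th
motivic Eisenstein class}.
\end{definition}

The normalization in \cite{Ki} differs from ours by the factor $-N^{k-1}$. For
the relation with Beilinson's original construction see \cite[\S6]{BL}.

Pulling back \eqref{eq:norm} along $a$ and using Lemma \ref{lem:cancel}, we
obtain the distribution relation
\begin{equation}\label{eq:dist}
\Eis^k(a)=m^k\sum_{mb=a}\Eis^k(b)\qquad(0\neq m\in\Z).
\end{equation}

\subsection{Proof of Theorem \ref{thm:manin}}\label{sec:manin}

As in \cite{SV} and \cite{Xu}, we work on the square of $\cE$. Indices are
taken modulo $3$.

Let $\Lambda$ be the lattice spanned by the $e_i$ and $A=\Lambda\otimes\cE$.
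Define linear forms $\ell_j$ on $\Lambda$ by
\begin{equation}\label{eq:forms}
\ell_i(e_i)=0,\qquad\ell_{i+1}(e_i)=1,\qquad\ell_{i+2}(e_i)=-1.
\end{equation}
Their sum is zero, and $(\ell_{i+1},\ell_{i+2})$ is the basis dual to
$(-e_{i+2},e_{i+1})$. The kernel $A_i$ of $\ell_i:A\to\cE$ is the image of the
embedding $e_i:\cE\to A$. Any two of the $A_i$ meet only in the zero section.

On $A^\circ:=A\setminus(A_0\cup A_1\cup A_2)$ we define, using (L4),
\[
\Xi_i:=(h_ie_i)\cdot\bigl(\ell_{i+1}^*\pol(h_{i+2})\cup
\ell_{i+2}^*\pol(h_{i+1})\bigr)
\in\Hom_{A^\circ}(\sH^{\otimes3},\Log_A(2)[2]).
\]
In this decomposition of $\Log_A$, the action of $h$ on the first factor is
$-he_{i+2}$, and on the second factor it is $he_{i+1}$.

\begin{lemma}\label{lem:Xi}
One has $\Xi_0+\Xi_1+\Xi_2=0$.
\end{lemma}

\begin{proof}
On $A_j\setminus0\cong\cE\setminus0$ consider the class
\[
\rho_j:=(h_{j+1}e_{j+1})(h_{j+2}e_{j+2})\cdot e_{j\#}\pol(h_j).
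\]
The class $\Xi_i$ has no residue along $A_i\setminus0$. Along
$A_{i+1}\setminus0$ its first factor has residue $-h_{i+2}e_{i+2}$. Its second
factor restricts to $e_{i+1\#}\pol(h_{i+1})$, because $\ell_{i+2}(e_{i+1})=1$.
So the residue of $\Xi_i$ there is $-\rho_{i+1}$.

Along $A_{i+2}\setminus0$ the second factor has residue $h_{i+1}e_{i+1}$. The
first factor restricts to $-e_{i+2\#}\pol(h_{i+2})$, by
$\ell_{i+1}(e_{i+2})=-1$ and \eqref{eq:norm} for $m=-1$. Moving the residue map
past a class of degree one gives a further sign. So the residue of $\Xi_i$
there is $+\rho_{i+2}$.

Hence all residues of $\Xi:=\Xi_0+\Xi_1+\Xi_2$ vanish. At each finite level of
$\Log_A$, the class $\Xi$ therefore extends to $A\setminus A_2$. By means of
$\ell_2$, this scheme is an elliptic curve over $S':=\cE\setminus0$ with zero
section $A_1\setminus0$. Apply Proposition \ref{prop:rigid} over $S'$, with
$c=1$ and $F=(\sH^\vee)^{\otimes3}\otimes\Log^{(m)}(1)$ for each $m$. By (L4)
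it shows that restriction from $A\setminus A_2$ to $A\setminus(A_1\cup A_2)$
is the zero morphism of pro-vector spaces. Thus $\Xi=0$.
\end{proof}

Let $x$ be the torsion section of $A^\circ$ with $\ell_j(x)=a_j$. By Lemma
\ref{lem:eis},
\[
x^*\Xi_i=-(h_0e_0)(h_1e_1)(h_2e_2)\cdot
\bigl(\Eis(a_{i+1})[-e_{i+2}]\cup\Eis(a_{i+2})[e_{i+1}]\bigr).
\]
Theorem \ref{thm:manin} follows from Lemma \ref{lem:Xi} and three applications
of Lemma \ref{lem:cancel}. \qed

\section{The Eisenstein distribution and modular symbols}\label{sec:dist}

In this section we construct the classes $\omega_C$. They have to be defined
on the whole building, and for this we must remove the hypothesis $a_i\neq0$
from the Manin relation.

\subsection{The Eisenstein distribution and its products}

For $r\in\Q^\times$ and $x\in\Q^2\setminus r\Z^2$ put
\[
\mu^k(1_{x+r\Z^2}):=r^k\Eis^k(x/r).
\]
By \eqref{eq:dist} this defines a linear map on
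$\{\varphi\in\cS(\Q)\mid\varphi(0)=0\}$. If $[t]$ denotes the action of
$t\in\GL_1(\Q)$ on test functions, then $\mu^k([t]\varphi)=t^k\mu^k(\varphi)$.
This is the homogeneity of a $k$-th moment, and in the $\ell$-adic realization
the Eisenstein classes are indeed moments of a measure \cite{Ki}.

We extend $\mu^k$ to all of $\cS(\Q)$ by
\[
\mu^0(1_{\Z^2}):=0,\qquad
\mu^k(1_{\Z^2}):=(2^k-1)^{-1}\mu^k\bigl(([2]-1)1_{\Z^2}\bigr)\quad(k\ge1).
\]
Since $[t]-1$ and $[2]-1$ commute, the homogeneity persists for $k\ge1$. For
$k=0$ one has
\[
\mu^0([t]\varphi)=\mu^0(\varphi)+\varphi(0)\kappa(t),\qquad
\kappa(t):=\mu^0([t]1_{\Z^2}),
\]
and $\kappa$ is a homomorphism on $\Q^\times$. The product expansion of the
Siegel units shows that
\begin{equation}\label{eq:prod}
\prod_{mb=0,\ b\ne0}g_b=m\qquad(m\ge1)
\end{equation}
modulo torsion. So $\kappa(t)$ is the class of the constant $t^{-1}$. As
$K_2(\Q)$ is torsion \cite[\S11]{Mil}, we get
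\begin{equation}\label{eq:kappa}
\kappa(s)\cup\kappa(t)=0\qquad(s,t\in\Q^\times).
\end{equation}
We write $\mu:=(\mu^k)_k:\cS(\Q)\to R^1(\Q)$.

\begin{definition}
Let $v=(v_1,\dots,v_n)$ be a basis of $W^\vee$ with dual basis
$(w_1,\dots,w_n)$. Define the linear map $\Phi_v:\cS(W)\to R^n(W)$ by
\[
\Phi_v(\varphi):=\mu(\varphi_1)[w_1]\cup\dots\cup\mu(\varphi_n)[w_n]
\quad\text{for }\varphi(y)=\prod_i\varphi_i(v_i(y)).
\]
\end{definition}

The map $\Phi_v$ is alternating under permutations of the $v_i$, and
$\Phi_{gv}(g\varphi)=g\Phi_v(\varphi)$ for $g\in\GL(W)$. With $K:=\ker v_1$,
the behaviour of $\mu$ under dilations gives
\begin{equation}\label{eq:rescale}
\Phi_{tv_1,v_2,\dots,v_n}(\varphi)=\Phi_v(\varphi)+
\kappa(t)\cup\Phi_{v_2|_K,\dots,v_n|_K}(\varphi|_{K^2}).
\end{equation}
For $n=1$ the last factor means $\varphi(0)$. In particular $\Phi_v(\varphi)$
does not depend on the signs of the $v_i$. It does not depend on their scaling
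at all if $\varphi$ vanishes on each $(\ker v_i)^2$.

\subsection{The Manin relation for all test functions}

\begin{proposition}\label{prop:manin-all}
Let $\dim W=2$ and let $v_0,v_1,v_2\in W^\vee$ be pairwise independent. Then
$\Phi_{v_1,v_2}+\Phi_{v_2,v_0}+\Phi_{v_0,v_1}=0$ on $\cS(W)$.
\end{proposition}

\begin{proof}
Let $K_i:=\ker v_i$, and let $s$ be given by $v_1|_{K_0}=sv_2|_{K_0}$. Replace
$v_0$ by $tv_0$. By two applications of \eqref{eq:rescale}, the value of the
sum at $\varphi$ changes by $\varphi(0)\kappa(t)\cup\kappa(s)$, which is zero by
\eqref{eq:kappa}. So the sum is an alternating, $\GL(W)$-equivariant function
$\Psi(K_0,K_1,K_2)$ of three distinct lines. By its definition it satisfies
the cocycle identity for any four distinct lines.

\emph{Step 1: $\varphi$ vanishes on all $K_i^2$.} Scale the $v_i$ so that their
sum is zero. Define $e_i$ by \eqref{eq:forms} with $\ell_j=v_j$, and let
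$\Lambda$ be the lattice they span. After a further common scaling, $\varphi$
is a linear combination of characteristic functions of cells $x+\Lambda^2$
which meet no $K_i^2$. For such a cell the assertion is Theorem
\ref{thm:manin} with $a_i=v_i(x)\bmod\Z^2$.

\emph{Step 2: $\varphi(0)=0$.} Fix $\psi\in\cS(K_0)$ with $\psi(0)=0$. Given
finitely many lines $K\neq K_0$, one can extend $\psi$ to a test function on
$W^2$ which vanishes on each $K^2$. Indeed, a cell $y+\Lambda_0^2\not\ni0$ in
$K_0^2$ extends to $y+(\Lambda_0\oplus\Z w)^2$, where $w\notin K_0$ is chosen so
that its projection to $K_0$ along each $K$ lies in $\Lambda_0$.

For distinct lines $K,K'\neq K_0$, let $r(K,K')$ be the value of
$\Psi(K_0,K,K')$ at an extension of $\psi$ which vanishes on $K^2$ and
$(K')^2$. By Step 1 this is well defined. The cocycle identity and Step 1 give
\[
r(K,K')+r(K',K'')=r(K,K'').
\]
Moreover $r(gK,gK')=g\,r(K,K')$ if $g$ is the identity on $K_0$.

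Choose a basis $e,f$ of $W$ with $K_0=\Q e$, $K_1=\Q f$ and $K_2=\Q(f+e)$.
Let $\delta$ and $u$ fix $e$, with $\delta f=2f$ and $uf=f+e/2$. With
$K:=\Q(f+e/2)$ we obtain
\[
r(K_1,K_2)=r(K_1,K)+r(K,K_2)=(1+u)\,\delta\,r(K_1,K_2).
\]
On $W^{\otimes d}$ the operator $(1+u)\delta$ is triangular with eigenvalues
$2^{j+1}$, $0\le j\le d$. None of these equals $1$, so $r(K_1,K_2)=0$.

The same holds with the three lines permuted. If $\varphi(0)=0$, we subtract
from $\varphi$ extensions of the above kind of its three restrictions to the
$K_i^2$. Step 1 applies to the difference, and so
$\Psi(K_0,K_1,K_2)(\varphi)=0$.

\emph{Step 3: the general case.} By Step 2,
$\Psi(K_0,K_1,K_2)(\varphi)=\varphi(0)\,r_0$ for some $r_0\in R^2(W)$. By
equivariance $r_0$ is fixed by the scalars. Hence it has degree zero and is
fixed by all of $\GL(W)$. An element of $\GL(W)$ which preserves $K_0$ and
interchanges $K_1$ and $K_2$ now shows that $r_0=-r_0$.
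\end{proof}

\subsection{The modular symbols of rank three}

Let $W=\Q^3$ and let $C$ be a cell with $0\notin C$. For each plane $K$ let
$v_K$ be a linear form with kernel $K$ and $v_K(\Lambda(C))=\Z$. It is unique up
to sign. Put
\[
[K_1,K_2,K_3]_C:=\Phi_{v_{K_1},v_{K_2},v_{K_3}}(1_C)\in R^3(W)
\]
if $K_1\cap K_2\cap K_3=0$, and $[K_1,K_2,K_3]_C:=0$ otherwise. This symbol is
alternating. It also satisfies the remaining relation of Ash and Rudolph
\cite{AR}.

\begin{lemma}\label{lem:cocycle}
For any four planes one has
\[
[K_1,K_2,K_3]_C-[K_0,K_2,K_3]_C+[K_0,K_1,K_3]_C-[K_0,K_1,K_2]_C=0.
\]
\end{lemma}

\begin{proof}
We write $i$ for $K_i$. The relation is trivial if two of the planes are equal,
or if all four contain a common line. Suppose next that $K_0,K_1,K_2$ are
distinct and contain a line $D\not\subset K_3$. Then
$\cS(W)=\cS(K_3)\otimes\cS(D)$, and the relation is Proposition
\ref{prop:manin-all} for the space $K_3$, multiplied by $\Phi_{v_{K_3}|_D}$.
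By symmetry the relation holds whenever three of the planes contain a common
line.

For four distinct planes, choose a plane $K$ containing $K_0\cap K_1$ and
$K_2\cap K_3$. The cases already treated give
\begin{align*}
[1,2,3]&=[1,2,K]+[1,K,3],&[0,2,3]&=[0,2,K]+[0,K,3],\\
[0,1,3]&=[0,K,3]+[K,1,3],&[0,1,2]&=[0,K,2]+[K,1,2].
\end{align*}
The alternating sum of the right hand sides is zero.
\end{proof}

Choose a plane $K_0$, and for each line $D$ a plane $K_D\supset D$. Consider
the $1$-cochain $(D\subset K)\mapsto[K_0,K_D,K]_C$ on $\cB$. By Lemma
\ref{lem:cocycle}, its value on a closed path which passes successively
through the planes $K_1,\dots,K_m,K_{m+1}=K_1$ is
\begin{equation}\label{eq:path}
\sum_{i=1}^m[K_0,K_i,K_{i+1}]_C,
\end{equation}
and this does not depend on $K_0$.

\begin{definition}
We denote by $\Omega_C\in H^1(\cB,R^3(W))$ the class of this cochain.
\end{definition}

\begin{proposition}\label{prop:Omega}
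The classes $\Omega_C$ satisfy conditions (a) and (b) of Theorem
\ref{thm:criterion}.
\end{proposition}

\begin{proof}
Condition (a) follows from the equivariance of $\Phi$. For (b), evaluate on a
closed path in $\cB_C$ and take $K_0=K_1$ in \eqref{eq:path}. The functions
$1_{C_j}$ vanish on $K^2$ for every plane $K$ that occurs. By
\eqref{eq:rescale} we may therefore use the same linear forms for all $C_j$,
and (b) follows from the linearity of $\Phi_v$.
\end{proof}

\section{Hecke operators and the cohomology of the building}

This section contains the proof of Theorem \ref{thm:criterion}. Throughout,
$W=\Q^3$, $G=\GL(W)$, and $V\subset W^{\otimes d}$ is irreducible with highest
weight $\lambda_1\ge\lambda_2\ge\lambda_3\ge0$.

\subsection{Neighbours of cells and Hecke operators}

For a cell $C=(x_1,x_2)+\Lambda^2$ let $M(C):=\Lambda+\Z x_1+\Z x_2$. This is the
smallest lattice $M$ with $C\subset M^2$. Fix $N\ge3$, and let $\cC$ be the set
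of cells with $0\notin C$ and $NM(C)\subset\Lambda(C)$. As $N$ is arbitrary, it
is enough to prove the theorem for $C\in\cC$. The group $G$ has finitely many
orbits on $\cC$. The stabilizer $\Gamma_C$ lies between $\GL(\Lambda(C))$ and its
principal congruence subgroup of level $N$.

For a plane $K=\ker\ell$ let $m(C,K)$ be the index of $\ell(\Lambda(C))$ in
$\ell(M(C))$. It divides $N$, and $K$ belongs to $\cB_C$ if and only if
$m(C,K)>1$.

\begin{lemma}\label{lem:connected}
The graph $\cB_C$ is non-empty and connected.
\end{lemma}

\begin{proof}
Since $M(C)\neq\Lambda(C)$, some linear form is integral on $\Lambda(C)$ but not
on $M(C)$. Its kernel lies in $\cB_C$. The same argument in $W/D$ shows that
every line $D$ of $\cB_C$ is contained in a plane of $\cB_C$. Finally, two
planes of $\cB_C$ meet in a line of $\cB_C$.
\end{proof}

\begin{definition}
Let $p$ be a prime, $0\le i\le3$, and $C\in\cC$ with lattices
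$\Lambda\subset M$. A \emph{$(p,i)$-neighbour} of $C$ is a non-empty set of the
form $C'=C\cap(M')^2$, where $pM\subset M'\subset M$ and $[M:M']=p^i$.
\end{definition}

The set $C\cap(M')^2$ is non-empty exactly when $M'+\Lambda=M$. It is then a
cell in $\cC$, with $\Lambda(C')=\Lambda\cap M'$ and $M(C')=M'$. It follows that
$m(C,K)$ divides $m(C',K)$ for every plane $K$.

Put $\epsilon_i(p):=(-1)^ip^{i(i-1)/2}$. The following identity is the place
where we use that there are more factors than the rank of the Tate module.

\begin{lemma}\label{lem:moebius}
For all $p$ and $C\in\cC$ one has
$\sum_{i=0}^3\epsilon_i(p)\sum_{C'}1_{C'}=0$, where $C'$ runs through the
$(p,i)$-neighbours of $C$.
\end{lemma}

\begin{proof}
Let $(y_1,y_2)\in C$. The span of $y_1$ and $y_2$ in $M/pM$ has codimension
$r\ge1$. By the Gaussian binomial theorem, the value of the sum at
$(y_1,y_2)$ is
\[
\sum_i\epsilon_i(p)\binom ri_p=\prod_{j=0}^{r-1}(1-p^j)=0.\qedhere
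\]
\end{proof}

By a \emph{family} we mean a collection $Z=(Z_C)_{C\in\cC}$ of subgraphs of
$\cB$, or of sets of vertices, or of sets of edges, such that $Z_{gC}=gZ_C$, and
$Z_C\subset Z_{C'}$ whenever $C'$ is a neighbour of $C$. Sets are regarded as
discrete spaces. We also allow the constant family $\mathrm{pt}$. Examples are
the constant family $\cB$ and the family $\cB_\bullet:=(\cB_C)$. Using
equivariant and ordinary cohomology respectively, we define
\[
\bH^j(Z):=\Bigl(\prod_{C}H^j_{\Gamma_C}(Z_C,V)\Bigr)^G,\qquad
\bH^j_0(Z):=\Bigl(\prod_{C}H^j(Z_C,V)\Bigr)^G .
\]
For a family of connected graphs, the spectral sequence of equivariant
cohomology gives an exact sequence
\begin{equation}\label{eq:five}
\bH^1(Z)\to\bH^1_0(Z)\xrightarrow{\partial}\bH^2(\mathrm{pt})\to\bH^2(Z).
\end{equation}
Arithmetic groups have finite dimensional cohomology and finitely many orbits
on the simplices of $\cB$. So the spaces $\bH^j(Z)$, and all terms of
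\eqref{eq:five}, are finite dimensional. If $Z$ is a family of vertices or
edges, an element $\beta\in\bH^j(Z)$ is an equivariant collection of classes
$\beta_{C,\sigma}\in H^j(\Gamma_{C,\sigma},V)$, where $\sigma\in Z_C$ and
$\Gamma_{C,\sigma}$ is the stabilizer of $\sigma$ in $\Gamma_C$.

\begin{definition}
Define operators on $\bH^j(Z)$ and $\bH^j_0(Z)$ by
\[
(T_{p,i}\beta)_C:=\sum_{C'}\beta_{C'}|_{Z_C},\qquad
\Theta_p:=\sum_{i=0}^3\epsilon_i(p)T_{p,i},
\]
where $C'$ runs through the $(p,i)$-neighbours of $C$.
\end{definition}

In the equivariant case the sum is formed after restriction to a sufficiently
small normal subgroup of finite index in $\Gamma_C$. It is invariant under
$\Gamma_C$, and it descends uniquely because $V$ is a $\Q$-vector space. The
operators for different primes commute. They are compatible with maps of
families, with \eqref{eq:five}, and with the long exact sequence that relates a
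graph to its vertices and edges.

We fix a prime $q\equiv1\bmod N$. Let $\Gamma_n(N)\subset\SL_n(\Z)$ be the
principal congruence subgroup. Every lattice $\Lambda'$ between $q\Z^n$ and
$\Z^n$ can be written as $g\Z^n$, with $g$ upper triangular, with diagonal
entries $1$ or $q$, and with $g\equiv1\bmod N$. The sum of these $g$, one for
each $\Lambda'$ of index $q^i$, defines the usual Hecke operator $T_i$ on the
cohomology of $\Gamma_n(N)$. We put
\[
\Theta^{(n)}:=\sum_{i=0}^n\epsilon_i(q)T_i .
\]
If $\Lambda(C)=\Z^3$, the $(q,i)$-neighbours of $C$ are exactly the cells $gC$
for these matrices $g$. Thus the action of $\Theta_q$ on
$\bH^2(\mathrm{pt})$ is given on each component by $\Theta^{(3)}$, after
restriction to $\Gamma_3(N)$.

\subsection{The interior cohomology}

Let $X_n=\SL_n(\R)/\mathrm{SO}(n)$. The interior cohomology $H_!$ of
$\Gamma_n(N)$ is the image of the cohomology with compact support of
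$\Gamma_n(N)\backslash X_n$.

\begin{proposition}\label{prop:interior}
Let $n\in\{2,3\}$ and let $V'\subset(\Q^n)^{\otimes d'}$ be a subrepresentation.
Then $\Theta^{(n)}$ is injective on $H^{n-1}_!(\Gamma_n(N),V')$.
\end{proposition}

\begin{proof}
Consider $V'\otimes\C$-valued forms on $X_n$ that are invariant under some
congruence subgroup. We use the $L^2$-product given by an admissible metric,
divided by the volume. For $g\in\GL_n(\Q)$ of positive determinant,
$\det(g)^{-d'/n}g$ acts as an isometry.

Let $\mathfrak H$ be the space of harmonic projections of closed
$(n-1)$-forms with compact support on $\Gamma_n(N)\backslash X_n$. It is a
quotient of the cohomology with compact support, so it is finite dimensional,
and it is stable under the $T_i$. A closed form with compact support differs
from its harmonic projection by an $L^2$-limit of differentials of compactly
supported forms. This difference is exact by Poincar\'e duality. Hence
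$\mathfrak H$ maps equivariantly onto $H_!^{n-1}\otimes\C$, and it suffices to
show that $\Theta^{(n)}$ is injective on $\mathfrak H$.

Put $s:=q^{d'/n}\ge1$ and $T_i=s^it_i$. Then $t_n=1$, and $t_1$ is a sum of
$\nu:=1+q+\dots+q^{n-1}$ isometries. The adjoint of $t_1$ is $t_{n-1}$, since
$g\mapsto qg^{-1}$ interchanges the two double cosets. Suppose that
$\eta\in\mathfrak H$ has norm one and $\Theta^{(n)}\eta=0$. Let
$\tau:=\langle t_1\eta,\eta\rangle$, so that $|\tau|\le\nu$. Pairing with $\eta$
gives
\[
1-s\tau+qs^2=0\quad(n=2),\qquad
1-s\tau+qs^2\bar\tau-q^3s^3=0\quad(n=3).
\]
In both cases the imaginary part shows that $\tau$ is real. We find
\[
\tau=qs+s^{-1}\quad(n=2),\qquad\tau=q^2s+q+s^{-1}\quad(n=3).
\]
These numbers exceed $\nu$ if $s>1$. So $s=1$ and $\tau=\nu$. This means that
$V'$ is trivial and that each of the $\nu$ isometries fixes $\eta$.

The stabilizer of $\eta$ in $\GL_n(\R)^+$ is closed, and it contains
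$\Gamma_n(N)$ and $\mathrm{diag}(1,\dots,1,q)$. By conjugation it contains the
elementary matrices with entry in $N\Z[1/q]$ at the places $(i,n)$ and $(n,i)$,
$i<n$. Hence it contains $\SL_n(\R)$. But $X_2$ has no non-zero invariant
$1$-form. Likewise $X_3$ has no non-zero invariant $2$-form, since its tangent
space is an absolutely irreducible orthogonal representation of
$\mathrm{SO}(3)$. This is a contradiction.
\end{proof}

\subsection{The stabilizers of the vertices}

For a vertex or an edge $\sigma$ of $\cB$, let $U_\sigma$ be the unipotent radical
of its stabilizer in $G$, with Lie algebra $\mathfrak u_\sigma$. By van Est's
theorem \cite{vE}, the cohomology of an arithmetic subgroup of $U_\sigma$ with
values in $V$ is $H^*(\mathfrak u_\sigma,V)$.

\begin{lemma}\label{lem:kostant}
Let $\Gamma\subset G$ be an arithmetic subgroup.
\begin{enumerate}
\item For every vertex $\sigma$, inflation is an isomorphism
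\[
H^1(\Gamma_\sigma/(\Gamma\cap U_\sigma),V^{U_\sigma})\cong H^1(\Gamma_\sigma,V).
\]
\item Every class in $H^1_\Gamma(\cB,V)$ restricts to zero in
$H^1(\Gamma\cap U_\sigma,V)$, for every edge $\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\sigma$ be a vertex. By Kostant's theorem \cite{Kos},
$H^1(\mathfrak u_\sigma,V)$ is the irreducible representation of the Levi
quotient with highest weight $(\lambda_1,\lambda_3-1,\lambda_2+1)$ if $\sigma$ is a
plane, and $(\lambda_2-1,\lambda_1+1,\lambda_3)$ if $\sigma$ is a line. In both
cases it is irreducible under $\SL_2$, of dimension
$\lambda_1-\lambda_3+2\ge2$. By Zariski density it has no invariants under
$\Gamma_\sigma$. The inflation-restriction sequence now gives (1).

Let $\sigma=(D\subset K)$ be an edge. The restriction in (2) comes both from
$\Gamma_D$ and from $\Gamma_K$. By (1) it therefore lies in both subspaces
\[
H^1(\mathfrak u_\sigma/\mathfrak u_D,V^{U_D})\quad\text{and}\quad
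H^1(\mathfrak u_\sigma/\mathfrak u_K,V^{U_K})
\]
of $H^1(\mathfrak u_\sigma,V)$. These are lines on which the diagonal torus acts
with the weights $(\lambda_1,\lambda_3-1,\lambda_2+1)$ and
$(\lambda_2-1,\lambda_1+1,\lambda_3)$. The weights are different, so the
intersection is zero.
\end{proof}

Let $\mathrm{Li}$, $\mathrm{Pl}$ and $\mathrm{Ed}$ be the families of lines,
planes and edges of $\cB_\bullet$.

\begin{definition}
A class $\beta\in\bH^1(\mathrm{Li})$ is \emph{cuspidal} if each $\beta_{C,D}$
restricts to zero on $\Gamma_C\cap U_\sigma$ for all edges $\sigma$ of $\cB$ at
$D$, including those outside $\cB_C$. The cuspidal classes form a subspace
$\bH^1_{\mathrm{cusp}}(\mathrm{Li})$ which is stable under all $T_{p,i}$.
\end{definition}

\begin{proposition}\label{prop:lines}
The operator $\Theta_q$ is injective on $\bH^1_{\mathrm{cusp}}(\mathrm{Li})$.
\end{proposition}

\begin{proof}
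Let $\beta$ be cuspidal and fix $(C,D)$. Choose a basis of $\Lambda(C)$ whose
first vector spans $D$. The Levi quotient is $\GL_1\times\GL_2$. On
$V':=V^{U_D}$ the first factor acts with weight $\lambda_1$, and the second by
the polynomial representation of highest weight $(\lambda_2,\lambda_3)$. By
Lemma \ref{lem:kostant}(1), the restriction of $\beta_{C,D}$ to the stabilizer
of $D$ in $\Gamma_3(N)$ is the inflation of a class
$b\in H^1(\Gamma_2(N),V')$. Inflation is injective in degree one. So $b$
vanishes at all cusps, that is, $b$ is interior.

The upper triangular matrices $g$ that give the neighbours of $C$ at $q$ fix
$D$. Hence $(\Theta_q\beta)_{C,D}$ corresponds to
$\sum_g\epsilon_{i(g)}(q)\,gb$, where $\det g=q^{i(g)}$ and $g$ acts through the
Levi quotient. Fix a lattice of index $q^j$ between $q\Z^2$ and $\Z^2$. Among
the lattices $g\Z^3$ that project onto it, one contains the first basis
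vector and has index $q^j$. The other $q^{2-j}$ have index $q^{j+1}$. Since
$q^{2-j}\epsilon_{j+1}(q)=-q^2\epsilon_j(q)$, the sum equals
\[
(1-q^{2+\lambda_1})\,\Theta^{(2)}b .
\]
By Proposition \ref{prop:interior} this vanishes only for $b=0$.
\end{proof}

\subsection{The primes dividing the level}

For a prime $p\mid N$ let $\mathrm{Pl}^p_C$ be the set of planes $K$ with
$p\mid m(C,K)$, and let $\mathrm{Ed}^p_C$ be the set of edges at these planes.
These sets form families. As $p$ runs through the prime divisors of $N$, they
cover $\mathrm{Pl}$ and $\mathrm{Ed}$.

\begin{proposition}\label{prop:planes}
The operator $\Theta_p$ is injective on $\bH^1(\mathrm{Pl}^p)$ and on
$\bH^0(\mathrm{Ed}^p)$.
\end{proposition}

\begin{proof}
Let $\bH^j$ be either space. For a pair $(C,\sigma)$ in the family, let
$K=\ker\ell$ be the plane of $\sigma$ and put $U:=U_K$. This group consists of
the transvections $u_w:y\mapsto y+\ell(y)w$ with $w\in K$, and it fixes
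$\sigma$. For a subgroup $\Delta$ of the stabilizer of $K$ we write
$\bar\Delta:=\Delta/(\Delta\cap U)$. Put $V_C:=V\cap\Lambda(C)^{\otimes d}$.

Let $\mathfrak L\subset\bH^j$ consist of the $\beta$ for which every
$\beta_{C,\sigma}$ comes from $H^j(\bar\Gamma_{C,\sigma},V_C^U)$. This is a
lattice in $\bH^j$. For $j=0$ that is clear, and for $j=1$ it follows from
Lemma \ref{lem:kostant}(1). We claim that a product $T$ of $n$ operators
$T_{p,i}$ with $i\ge1$ preserves $\mathfrak L$, and maps it into
$p\mathfrak L$ if $p^n>N^2$. As $T_{p,0}=1$, this makes $\Theta_p$ unipotent on
$\mathfrak L/p\mathfrak L$ and proves the proposition.

Fix $\beta\in\mathfrak L$ and $(C,\sigma)$, and put $\Gamma:=\Gamma_{C,\sigma}$.
The class $(T\beta)_{C,\sigma}$ is a sum over chains
$C=C_0\supset C_1\supset\dots\supset C_n$ of successive neighbours, and $\Gamma$
permutes these chains. The orbit of a chain with stabilizer $\Delta$
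contributes $\cores_\Delta^\Gamma(\beta_{C_n,\sigma}|_\Delta)$. Since
$V_{C_n}\subset V_C$, the class $\beta_{C_n,\sigma}|_\Delta$ is the inflation of
some $b\in H^j(\bar\Delta,V_C^U)$. Factoring the corestriction through
$\Delta\cdot(\Gamma\cap U)$, we get
\[
\cores_\Delta^\Gamma(\inf b)=[\Gamma\cap U:\Delta\cap U]\cdot
\inf\bigl(\cores_{\bar\Delta}^{\bar\Gamma}b\bigr).
\]
So $T\beta\in\mathfrak L$. It remains to see that $p$ divides the index if
$p^n>N^2$.

Write $\Lambda=\Lambda(C)$, $M=M(C)$ and $M_k=M(C_k)$. Then
$C_k=C\cap M_k^2$ and $p^nM\subset M_k$. The $p^n$-th power of an element of the
abelian group $\Gamma\cap U$ acts trivially on $M/p^nM$, so it fixes the chain.
The index is therefore a power of $p$.

Suppose that the index is $1$. Normalize $\ell$ by $\ell(M)=\Z$, so that
$\ell(\Lambda)\subset p\Z$. As $M_n+\Lambda=M$ and $p^nM\subset M_n$, there is a
$y\in M_n$ with $\ell(y)=1$. For $w\in K\cap\Lambda$, the transvection $u_w$
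moves every vector of $M$ by an element of $\Lambda$. Hence it lies in
$\Gamma\cap U$ and preserves $M_n$, and so $w=u_wy-y\in M_n$. Thus
$K\cap\Lambda\subset M_n$, and
\[
p^n\le[M:M_n]=[K\cap M:K\cap M_n]\le[K\cap M:K\cap\Lambda]\le N^2.
\]
This proves the claim.
\end{proof}

\subsection{Proof of Theorem \ref{thm:criterion}}\label{sec:criterion}

By (a), the $\omega_C$ define an element $\omega\in\bH^1_0(\cB)$. We have to show
that its restriction $\omega^\circ\in\bH^1_0(\cB_\bullet)$ is zero. By (b) and
Lemma \ref{lem:moebius},
\begin{equation}\label{eq:killed}
\Theta_p\,\omega^\circ=0\quad\text{for all primes }p.
\end{equation}

We first lift $\omega$ to equivariant cohomology. The sequence \eqref{eq:five}
applies to $\cB$ and, by Lemma \ref{lem:connected}, to $\cB_\bullet$. The class
$\partial\omega=\partial\omega^\circ\in\bH^2(\mathrm{pt})$ is killed by
$\Theta_q$, and it maps to zero in $\bH^2(\cB)$. By \cite[\S8.4]{BS}, the
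equivariant cohomology of $\cB$ under $\Gamma_3(N)$ is the cohomology of the
Borel--Serre boundary of $\Gamma_3(N)\backslash X_3$. So each component of
$\partial\omega$ restricts to an interior class of $\Gamma_3(N)$ which is killed
by $\Theta^{(3)}$. Proposition \ref{prop:interior} gives $\partial\omega=0$.
Hence $\omega$ is the image of some $\beta\in\bH^1(\cB)$.

Let $\cK\subset\bH^1(\cB_\bullet)$ be the preimage of
$\bH^1_{\mathrm{cusp}}(\mathrm{Li})$. By Lemma \ref{lem:kostant}(2), the
restriction of $\beta$ to $\cB_\bullet$ lies in $\cK$. So $\omega^\circ$ is in
the image of $\cK$. The long exact sequence for the vertices and edges of a
graph gives an exact sequence
\begin{equation}\label{eq:graph}
\bH^0(\mathrm{Ed})\to\cK\to
\bH^1(\mathrm{Pl})\oplus\bH^1_{\mathrm{cusp}}(\mathrm{Li}).
\end{equation}

For a finite dimensional space $H$ with commuting operators $\Theta_p$,
$p\mid Nq$, let $H^\flat$ be the largest subspace on which they are all
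nilpotent. This is a functorial direct summand, so $H\mapsto H^\flat$ is exact.
By Proposition \ref{prop:lines} we have
$\bH^1_{\mathrm{cusp}}(\mathrm{Li})^\flat=0$. The spaces $\bH^1(\mathrm{Pl})$
and $\bH^0(\mathrm{Ed})$ embed equivariantly into
$\bigoplus_{p\mid N}\bH^1(\mathrm{Pl}^p)$ and
$\bigoplus_{p\mid N}\bH^0(\mathrm{Ed}^p)$. By Proposition \ref{prop:planes}
their $\flat$-parts vanish as well. Thus \eqref{eq:graph} gives $\cK^\flat=0$.
By \eqref{eq:killed}, $\omega^\circ$ is in the image of $\cK^\flat$, and so
$\omega^\circ=0$. \qed

\section{Triple products and symbols of modular units}

We now combine the results of the last two sections.

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Let $W=\Q^3$. The factor of degree $d$ of $R^3(W)$ embeds into a direct sum of
copies of $W^{\otimes d}$. Hence the $G$-equivariant linear maps from $R^3(W)$
to irreducible representations $V\subset W^{\otimes d}$, $d\ge0$, separate
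points. By Proposition \ref{prop:Omega}, Theorem \ref{thm:criterion} applies to
the images of the $\Omega_C$ under each such map. So $\Omega_C$ vanishes on
every closed path in $\cB_C$.

Let $(w_1,w_2,w_3)$ be the standard basis of $W$, let $(v_1,v_2,v_3)$ be the
dual basis, and put $K_i:=\ker v_i$. Choose $x\in W^2$ with
$v_i(x)\equiv a_i\bmod\Z^2$, and let $C:=x+(\Z^3)^2$. Since the $a_i$ are
non-zero, the hexagon through $K_1,K_2,K_3$ lies in $\cB_C$. Formula
\eqref{eq:path} with $K_0=K_1$ gives
\[
0=[K_1,K_2,K_3]_C=\Eis(a_1)[w_1]\cup\Eis(a_2)[w_2]\cup\Eis(a_3)[w_3].
\]
Under the decomposition $\Sym(W\otimes\sH)=(\Sym\sH)^{\otimes3}$, the components
of the right hand side are the products in the theorem. They vanish in the
limit over all levels, and therefore already on $Y(N)$. \qed

\subsection{Proof of Corollary \ref{cor:units}}\label{sec:units}

For a field $F$ one has $H^n(F,\Q(n))=K_n^M(F)\otimes\Q$, compatibly with
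products \cite{Tot}. So (1) follows from Theorem \ref{thm:main} with
$k_1=k_2=k_3=0$, by restriction to the generic point.

For (2), let $Y'=Y(N)/J$. The space $\cO(Y(N))^\times\otimes\Q$ is spanned by
$\Q(\zeta_N)^\times$ and the Siegel units \cite[Ch.~2]{KL}. Write
$u\in\cO(Y')^\times$ in this way and average over $J$. The group $J$ permutes
the Siegel units and acts on $\Q(\zeta_N)$ through the determinant, which is
surjective. So $u$ lies in the span of $\Q^\times$ and the Siegel units. By
\eqref{eq:prod} it lies in the span of the Siegel units of some level $N'$
divisible by $N$.

By (1), the symbol $\{u_1,u_2,u_3\}$ thus becomes torsion in a finite extension
$\Q(Y(N'))$ of $\Q(Y')$. Taking the norm shows that it is torsion in
$K_3^M(\Q(Y'))$. \qed

\end{document}
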